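\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Oo}{\mathcal O}
\newcommand{\msf}{\operatorname{MSF}}
\newcommand{\delete}{\textnormal{\textsf{delete}}}
\newcommand{\add}{\textnormal{\textsf{add}}}
\newcommand{\load}{\textnormal{\textsf{load}}}

\title{Simpler and Faster Fully-Dynamic Minimum Spanning Forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain a minimum spanning forest of a simple graph under edge insertions
and deletions in $\Oo(\log^3 n)$ amortized time per update. This implies, with a
much shorter proof, the $\Oo(\log^4 n/\log\log n)$ bound of Holm, Rotenberg, and
Wulff-Nilsen (ESA~'15). The data structure is deterministic, accesses weights
only through comparisons, and is built from balanced search trees and standard
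dynamic trees.
\end{abstract}

\section{Introduction}\label{sec:Intro}

In the fully-dynamic minimum spanning forest (MSF) problem, a weighted simple
graph on $n$ fixed vertices is changed by a sequence of edge insertions and
deletions. After each update, the data structure must report which edges entered
or left the MSF. As is usual for amortized bounds, the graph starts with no
edges; any other initial graph is entered by inserting its edges.

The first sublinear update time, $\Oo(\sqrt m)$ for a graph with $m$ edges, is
due to Frederickson~\cite{Fre85}, and sparsification~\cite{EGIN97} brings it down
to $\Oo(\sqrt n)$. Allowing amortization, Henzinger and King~\cite{HK01} reached
$\Oo(n^{1/3}\log n)$, and Holm, de Lichtenberg, and Thorup~\cite{HLT01} reached
$\Oo(\log^4 n)$. Holm, Rotenberg, and Wulff-Nilsen~\cite{HRW15} then obtained
$\Oo(\log^4 n/\log\log n)$ expected amortized time on the Word-RAM, and a
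deterministic bound larger by a factor of $\log\log\log n$. To our knowledge,
these are the best amortized bounds to date.

We give a simple proof of their theorem, which in fact yields a deterministic
bound of $\Oo(\log^3 n)$. Apart from textbook facts about spanning forests, the
only results we use without proof are the $\Oo(\log n)$ operation times of
balanced search trees, Euler tour trees, and link-cut trees.

\subsection{Related Work}\label{subsec:Related}

The bounds of~\cite{HLT01} and~\cite{HRW15} are both proved in two steps. The
first is a decremental (deletions-only) structure. The second is a reduction,
originating with Henzinger and King~\cite{HK01}, that distributes the non-tree
edges over $\Oo(\log n)$ decremental structures by the logarithmic method of
Bentley and Saxe~\cite{BS80}. To make the small structures cheap to rebuild, the
reduction contracts tree paths into super-edges. The speed-up in~\cite{HRW15}
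keeps this reduction and implements the decremental structure with the cluster
forests and local trees of Thorup~\cite{Tho00} and Wulff-Nilsen~\cite{Wul13},
extended with shortcuts and integer priority queues. We need none of
super-edges, local trees, shortcuts, or integer priority queues.

We do borrow the following. Edge levels, the bound on cluster sizes, and the
search of the smaller side in order of weight come from~\cite{HLT01}. Our order
invariant takes the place of the cycle invariant of that paper; see Tseng et
al.~\cite{TDS22} for a related discussion of the order in which edges may change
level. Our buckets are those of the logarithmic method, and representing an edge
set by its MSF is the idea behind sparsification~\cite{EGIN97}.

The known lower bound is $\Omega(\log n)$, by P{\u a}tra{\c s}cu and
Demaine~\cite{PD04}. Worst-case update time is a separate line of work, where
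randomized structures achieve $n^{o(1)}$~\cite{NSW17} and, recently,
polylogarithmic time~\cite{MPY26}.

\subsection{Idea and paper outline}\label{subsec:Idea}

In the reduction of~\cite{HLT01}, one deletion may produce a replacement edge in
each of $\Oo(\log n)$ structures. These edges are inserted anew, and each then
takes part in $\Oo(\log n)$ rebuilds at a price of $\Oo(\log^2 n)$ per rebuild.
We instead arrange the structures in a chain, where each structure contains the
forest of the one before it. A replacement edge is simply handed to the next
structure, in which it is guaranteed to arrive as a \emph{non-tree} edge. This
reduction is given in Section~\ref{sec:Reduction}.

In Section~\ref{sec:Structure}, we show that a variant of the decremental
structure of~\cite{HLT01} can accept non-tree edges directly, which saves a
logarithmic factor. Moreover, its invariant on weights is vacuous when all
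non-tree edges have level $0$, whatever the levels of the tree edges. A rebuild
therefore only has to reset the non-tree edges. The forest can stay where it is,
so there is no reason to contract it.

\section{Reduction to Restricted MSF}\label{sec:Reduction}

Logarithms are base $2$, and $n\ge2$. Ties between weights are broken by the
names of the endpoints, so every edge set $X$ has a unique MSF, denoted
$\msf(X)$. Its edges are \emph{tree edges}, and the other edges of $X$ are
\emph{non-tree edges}. The \emph{tree path} of a non-tree edge is the path in the
MSF between its endpoints. A \emph{candidate} for a tree edge $e$ is a non-tree
edge whose tree path contains $e$.

We use the following standard facts. An edge is a non-tree edge if and only if it
is the heaviest edge of some cycle, and it is then heavier than every edge on its
tree path. Deleting a non-tree edge does not change the MSF. When a tree edge is
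deleted, its lightest candidate, if there is one, is the only edge to enter the
MSF; we call it the \emph{replacement}. An inserted edge is added to the MSF, and
if this closes a cycle, the heaviest edge of the cycle is dropped. Finally, a
non-tree edge of $Y$ is also a non-tree edge of $X\cup Y$, so
\begin{equation}\label{eq:Sparsify}
  \msf(X\cup\msf(Y))=\msf(X\cup Y).
\end{equation}

A \emph{restricted MSF structure} stores an initially edgeless simple graph $H$
on the $n$ vertices, its MSF, and a list of its non-tree edges. It supports three
operations, each of which reports the changes to the MSF and counts as a certain
number of \emph{units}:
\begin{itemize}
\item $\delete(e)$ removes $e$ from $H$, if present. This is one unit.
\item $\add(e)$ inserts a new edge $e$, which is promised to be a non-tree edge
  of $H+e$. This is one unit.
\item $\load(B)$ inserts an arbitrary nonempty set $B$ of new edges. This is
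  $|B|+N$ units, where $N$ is the number of non-tree edges before the call.
\end{itemize}

\begin{lemma}\label{Lem:Reduction}
Suppose there is a restricted MSF structure with amortized time
$t=\Omega(\log n)$ per unit. Then fully-dynamic MSF can be maintained in
$\Oo(t\log n)$ amortized time per update.
\end{lemma}

\begin{proof}
Let $r=\lceil2\log n\rceil$. We partition the current edge set $E$ into buckets
$E_0,\dots,E_r$ with $|E_i|\le2^i$, and write
$E_{>i}=E_{i+1}\cup\dots\cup E_r$. For each $i$, we keep a restricted structure
$A_i$ that stores the graph
\[
  G_i=E_i\cup\msf(E_{>i}).
\]
By~\eqref{eq:Sparsify}, the forest of $A_i$ is $\msf(E_i\cup E_{>i})$. Thus $G_i$
consists of $E_i$ and, for $i<r$, the forest of $A_{i+1}$. The forest of $A_0$ is
$\msf(E)$, so $A_0$ supplies the output. Since $G_i$ is a forest plus $|E_i|$
edges, it has at most $2^i$ non-tree edges.

\emph{Deleting an edge $e$.} Remove $e$ from its bucket. Then, for
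$i=r,\dots,0$, do the following in $A_i$: if $A_{i+1}$ has just reported a
replacement $f$, call $\add(f)$; in any case, call $\delete(e)$ afterwards.

The call $\add(f)$ is legal. Indeed, $f$ was a non-tree edge of the old $E_{>i}$.
So it is not in $G_i$, and it is heavier than every edge on its tree path in the
old $\msf(E_{>i})$, all of which $A_i$ still contains. As $\add$ never changes a
forest, the forest of $A_{i+1}$ has changed at most by losing $e$ and gaining
$f$. Hence $A_i$ ends up storing the correct graph. The deletion uses at most
$2(r+1)$ units.

\emph{Inserting an edge $e$.} Suppose this is the $s$th insertion, and let
$j\le r$ be largest such that $2^j$ divides $s$. In terms of the old buckets,
define
\[
  B_i=\{e\}\cup E_0\cup\dots\cup E_{i-1}\qquad(0\le i\le j),
\]
so that $|B_i|\le2^i$. Put the edges of $B_j$ into $E_j$, leaving
$E_0,\dots,E_{j-1}$ empty. For each $i\le j$, call $\load(B_i)$ in $A_i$, and if
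$i<j$, go on to $\delete$ all non-tree edges of $A_i$.

The buckets follow a binary counter: for $i<r$, bucket $E_i$ is empty whenever
bit $i$ of the number of insertions so far is $0$. So if $j<r$, then $E_j$ was
empty and now has at most $2^j$ edges. Also, $|E_r|\le n^2\le2^r$ at all times.

For $i>j$, the graph $G_i$ does not change. For $i\le j$, the $\load$ leaves
$A_i$ with the graph $B_i\cup E_i\cup\msf(E_{>i})$, again in terms of the old
buckets. For $i=j$, this is the new $G_j$. For $i<j$, its MSF is $\msf(E+e)$
by~\eqref{eq:Sparsify}, and only this forest survives the deletions. It is the
new $G_i$, because the new $E_i$ is empty and the new $E_{>i}$ is $E+e$.

In $A_i$, the $\load$ is at most $2^{i+1}$ units, and it leaves at most
$|B_i|+|E_i|\le2^{i+1}$ non-tree edges to delete. Only every $2^i$th insertion
involves $A_i$. Hence $s$ insertions use at most $4s$ units in each of the $r+1$
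structures.

Altogether, we use $\Oo(\log n)$ units per update, amortized. Keeping the buckets
in search trees adds $\Oo(\log n)$ time per unit.
\end{proof}

\section{A Simple Data Structure for Restricted MSF}\label{sec:Structure}

We now construct a restricted structure with $t=\Oo(\log^2 n)$. Let $H$ be the
stored graph and $F$ the stored forest. Every edge $e$ has a \emph{level}
$\ell(e)\in\{0,\dots,\ell_{\max}\}$, where $\ell_{\max}=\lfloor\log n\rfloor$.
Let $H_k$ and $F_k$ be the subgraphs of $H$ and $F$ consisting of all vertices
and the edges of level at least $k$. A \emph{level $k$ cluster} is a connected
component of $H_k$, regarded as a subgraph. An edge \emph{borders} a cluster if
it has one or both endpoints in the cluster but is not an edge of it. For a level
$k$ cluster, such an edge has level less than $k$. We maintain two invariants.
\begin{description}
\item[Size invariant:] A level $k$ cluster has at most $n/2^k$ vertices.
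\item[Order invariant:] Every non-tree edge of a cluster is lighter than every
  edge that borders the cluster.
\end{description}
Both are automatic at level $0$, since nothing borders a component of $H$. By the
size invariant, no edge has level $\ell_{\max}$, so there is always room to raise
a level by one.

\begin{lemma}\label{Lem:Closed}
Let $g$ be a non-tree edge of a cluster $C$. A path or cycle that meets $C$ and
has only edges lighter than $g$ is contained in $C$.
\end{lemma}
\begin{proof}
Otherwise, one of its edges borders $C$, contradicting the order invariant.
\end{proof}

In particular, a cluster contains the tree path of each of its non-tree edges.
Hence the trees of $F_k$ are spanning trees of the level $k$ clusters.

\begin{lemma}\label{Lem:Candidates}
Let $f$ be a candidate for a tree edge $e$. Then $e$, and every candidate for $e$
that is lighter than $f$, has level at least $\ell(f)$.
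\end{lemma}
\begin{proof}
Let $C$ be the level $\ell(f)$ cluster containing $f$. It contains the tree path
of $f$, and therefore $e$. A lighter candidate forms with its own tree path a
cycle through $e$ whose edges are all lighter than $f$. By
Lemma~\ref{Lem:Closed}, this cycle lies in $C$.
\end{proof}

\subsection{Handling deletions}\label{subsec:Del}

To perform $\delete(e)$ with $e=(u,v)$, remove $e$ from $H$. If $e$ was a
non-tree edge, we are done. Otherwise, remove it from $F$ as well, and run the
following \emph{round} for $k=\ell(e),\dots,0$.
\begin{enumerate}
\item Let $S$ be the vertex set of the smaller of the two trees of $F_k$
  containing $u$ and $v$.
\item While some edge of level exactly $k$, tree or non-tree, has an endpoint in
  $S$, let $x$ be the lightest such edge. If both endpoints of $x$ are in $S$,
  raise $\ell(x)$ to $k+1$. Otherwise, make $x$ a tree edge, report it as the
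  replacement, and end the operation.
\end{enumerate}

\begin{lemma}\label{Lem:Delete}
The operation $\delete(e)$ updates the MSF correctly and preserves both
invariants.
\end{lemma}
\begin{proof}
Removing an edge preserves the invariants: each new cluster lies in an old
cluster of the same level, and any edge bordering the new one also bordered the
old one. So assume that $e$ was a tree edge. Below, candidates are candidates for
$e$ before the operation, and Lemmas~\ref{Lem:Closed} and~\ref{Lem:Candidates}
are applied only to that state.

Consider round $k$, and let $C_k$ be the level $k$ cluster that contained $e$.
Only levels that were already at least $k$ have been raised, so apart from the
loss of $e$, the graphs $H_k$ and $F_k$ are as they were. The two trees in step~1
thus partition the vertices of $C_k$, and $|S|\le n/2^{k+1}$. Moreover,
\begin{equation}\label{eq:Cross}
\text{an edge of $H_k$ has exactly one endpoint in $S$ if and only if it is a
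candidate.}
\end{equation}
Indeed, an edge of $H_k$ leaving $S$ lies in $C_k$ and so joins the two trees.
Conversely, the tree path of a candidate in $H_k$ has level at least $k$ and
passes through $e$, so its ends lie one in each tree.

By~\eqref{eq:Cross}, candidates are never raised, and round $k$ reports the
lightest candidate of level $k$ if there is one. No candidate has level above
$\ell(e)$, by Lemma~\ref{Lem:Candidates}. Hence round $k$ is reached only if no
candidate has level above $k$, and nothing is reported only if there is no
candidate at all. A candidate reported in round $k$ is the lightest of all, since
by Lemma~\ref{Lem:Candidates} a lighter one would have level at least $k$. Making
it a tree edge changes no cluster and preserves the invariants.

It remains to check that raising an edge $x$ in round $k$ preserves the
invariants. The only new cluster is the level $k+1$ cluster $C$ formed by $x$ and
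the one or two level $k+1$ clusters that $x$ bordered. No candidate has level
above $k$, so by~\eqref{eq:Cross} no edge of $H_{k+1}$ leaves $S$. Thus all
vertices of $C$ are in $S$, which gives the size invariant. For the order
invariant, let $g$ be a non-tree edge of $C$ and let $y$ border $C$.
\begin{itemize}
\item If $\ell(y)<k$, then $y$ borders the level $k$ cluster containing $C$, so
  $g$ is lighter than $y$.
\item If $\ell(y)=k$, then $x$ is lighter than $y$ by the choice of $x$. Either
  $g=x$, or $g$ lay in a cluster that $x$ bordered and so is lighter than $x$.
  In both cases, $g$ is lighter than $y$.\qedhere
\end{itemize}
\end{proof}

\subsection{Handling insertions}\label{subsec:Ins}

To perform $\add(e)$ with $e=(u,v)$, find the largest $k$ such that the level $k$
cluster of $u$ or of $v$ contains a non-tree edge heavier than $e$. Take $k=0$ if
there is no such level. Insert $e$ as a non-tree edge of level $k$.

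To perform $\load(B)$, first reset all non-tree edges to level $0$. Then insert
the edges of $B$ one at a time, at level $0$. Each is added to $F$, and if it
closes a cycle, the heaviest edge of that cycle becomes a non-tree edge and is
reset to level $0$. All other tree edges keep their levels.

\begin{lemma}\label{Lem:Insert}
The operations $\add(e)$ and $\load(B)$ update the MSF correctly and preserve
both invariants.
\end{lemma}
\begin{proof}
The forest is correct by the promise on $e$ and by the standard insertion rule,
respectively.

Consider $\add(e)$. At levels above $k$, the clusters are unchanged, and by the
choice of $k$, the edge $e$ is heavier than all non-tree edges of the clusters it
borders. If $k=0$, nothing more is needed. Otherwise, let $C$ be a level $k$
cluster that contains $u$ or $v$ and has a non-tree edge $g$ heavier than $e$.
The tree path of $e$ has only edges lighter than $e$, so it lies in $C$ by
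Lemma~\ref{Lem:Closed}. Hence at each level up to $k$, the edge $e$ joins the
cluster containing $C$ without changing its vertex set. The edges bordering that
cluster are heavier than $g$, and therefore heavier than $e$.

During $\load(B)$, each $H_k$ with $k\ge1$ only loses edges, which preserves the
size invariant. Afterwards, no such $H_k$ contains a non-tree edge, so the order
invariant is vacuous.
\end{proof}

\subsection{Performance}\label{subsec:Performance}

We use two standard deterministic structures for a forest on at most $n$ vertices
that changes by edge insertions and deletions. Both take $\Oo(\log n)$ amortized
time per operation.
\begin{itemize}
\item \emph{Euler tour trees}~\cite{HK99,Tar97} test whether two vertices are in
  the same tree and return the number of vertices of a tree. They also allow keys
  on the vertices to be changed, and return the minimum or maximum key in a tree.
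\item \emph{Link-cut trees}~\cite{ST83} return the heaviest edge on the path
  between two given vertices.
\end{itemize}

We keep $F$ in link-cut trees, each $F_k$ in Euler tour trees, and the edges of
$H$ in a search tree indexed by their endpoints. For each vertex $v$ and level
$k$, we keep two search trees ordered by weight:
\begin{itemize}
\item $X_k(v)$ holds the edges at $v$ of level exactly $k$;
\item $Y_k(v)$ holds the non-tree edges at $v$ of level at least $k$.
\end{itemize}
In $F_k$, vertex $v$ has the two keys $\min X_k(v)$ and $\max Y_k(v)$, taken to
be $+\infty$ and $-\infty$ for empty sets. The first gives the edge $x$ in step~2
of $\delete$. The second gives the heaviest non-tree edge of a level $k$ cluster,
which is what $\add$ needs. Each such query takes $\Oo(\log n)$ time. The records
of a vertex are created in $\Oo(\log n)$ time when it first receives an edge, so
no preprocessing is needed.

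Raising an edge from level $k$ to $k+1$ moves it from $X_k$ to $X_{k+1}$ at its
two endpoints, and either links it in $F_{k+1}$ or adds it to $Y_{k+1}$ at its
endpoints. With the key updates, this takes $\Oo(\log n)$ time. Any other change
to an edge (inserting it, removing it, changing whether it is a tree edge, or
resetting its level) takes $\Oo(\log n)$ time per level, hence $\Oo(\log^2 n)$
time.

Each unit involves $\Oo(1)$ such other changes and, apart from the iterations of
step~2 that raise an edge, $\Oo(\log n)$ queries. To pay for those iterations,
let every edge $e$ hold $\ell_{\max}-\ell(e)$ credits, each worth $\Oo(\log n)$
time. A raise releases one credit, which pays for its iteration. New credits are
needed only when an edge is inserted or reset to level $0$. This happens $\Oo(1)$
times per unit and requires at most $\ell_{\max}$ credits each time.

The amortized time per unit is therefore $t=\Oo(\log^2 n)$, and
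Lemma~\ref{Lem:Reduction} gives the result.

\begin{theorem}\label{Thm:Main}
A minimum spanning forest of a simple graph on $n$ vertices can be maintained
deterministically under edge insertions and deletions in $\Oo(\log^3 n)$
amortized time per update. In particular, updates take
$\Oo(\log^4 n/\log\log n)$ amortized time on a RAM with standard instructions.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BS80}
J.~L. Bentley and J.~B. Saxe, \emph{Decomposable searching problems I:
Static-to-dynamic transformation}, J. Algorithms \textbf{1} (1980), 301--358.

\bibitem{EGIN97}
D.~Eppstein, Z.~Galil, G.~F. Italiano, and A.~Nissenzweig,
\emph{Sparsification---a technique for speeding up dynamic graph algorithms},
J. ACM \textbf{44} (1997), 669--696.

\bibitem{Fre85}
G.~N. Frederickson, \emph{Data structures for on-line updating of minimum
spanning trees, with applications}, SIAM J. Comput. \textbf{14} (1985),
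781--798.

\bibitem{HK99}
M.~R. Henzinger and V.~King, \emph{Randomized fully dynamic graph algorithms with
polylogarithmic time per operation}, J. ACM \textbf{46} (1999), 502--516.

\bibitem{HK01}
M.~R. Henzinger and V.~King, \emph{Maintaining minimum spanning forests in
dynamic graphs}, SIAM J. Comput. \textbf{31} (2001), 364--374.

\bibitem{HLT01}
J.~Holm, K.~de Lichtenberg, and M.~Thorup, \emph{Poly-logarithmic deterministic
fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and
biconnectivity}, J. ACM \textbf{48} (2001), 723--760.

\bibitem{HRW15}
J.~Holm, E.~Rotenberg, and C.~Wulff-Nilsen, \emph{Faster fully-dynamic minimum
spanning forest}, Proc. ESA, LNCS 9294, 2015, pp.~742--753. arXiv:1407.6832.

\bibitem{MPY26}
S.~Meierhans, M.~Probst Gutenberg, and Y.-C. Yeh, \emph{Dynamic connectivity,
minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case
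update time}, arXiv:2610.00491, 2026.

\bibitem{NSW17}
D.~Nanongkai, T.~Saranurak, and C.~Wulff-Nilsen, \emph{Dynamic minimum spanning
forest with subpolynomial worst-case update time}, Proc. FOCS, 2017.
arXiv:1708.03962.

\bibitem{PD04}
M.~P{\u a}tra{\c s}cu and E.~D. Demaine, \emph{Lower bounds for dynamic
connectivity}, Proc. STOC, 2004.

\bibitem{ST83}
D.~D. Sleator and R.~E. Tarjan, \emph{A data structure for dynamic trees},
J. Comput. System Sci. \textbf{26} (1983), 362--391.

\bibitem{Tar97}
R.~E. Tarjan, \emph{Dynamic trees as search trees via Euler tours, applied to the
network simplex algorithm}, Math. Programming \textbf{78} (1997), 169--177.

\bibitem{Tho00}
M.~Thorup, \emph{Near-optimal fully-dynamic graph connectivity}, Proc. STOC,
2000.

\bibitem{TDS22}
T.~Tseng, L.~Dhulipala, and J.~Shun, \emph{Parallel batch-dynamic minimum
spanning forest and the efficiency of dynamic agglomerative graph clustering},
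Proc. SPAA, 2022. arXiv:2205.04956.

\bibitem{Wul13}
C.~Wulff-Nilsen, \emph{Faster deterministic fully-dynamic graph connectivity},
Proc. SODA, 2013.

\end{thebibliography}

\end{document}
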